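\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\fg{{\mathfrak g}}
\def\Br{\mathrm{Br}}
\def\Pic{\mathrm{Pic}}
\def\GL{\mathrm{GL}}
\def\disc{\mathrm{disc}}
\def\rB{\mathrm{B}}

\title[Stably birational cubic surfaces]{Minimal cubic surfaces and stable birationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Manin, birational minimal cubic surfaces are isomorphic. We prove that this fails for stable birationality. Over every number field, we construct infinitely many pairwise nonbirational minimal cubic surfaces, all of which are stably birational to the same Ch\^atelet surface.
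\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $S$ be a smooth cubic surface over a field $k$ of characteristic zero. Assume that $S$ is {\em minimal}, i.e., no Galois orbit of lines consists of pairwise disjoint lines; equivalently, $\Pic(S)$ has rank one. The birational geometry of $S$ is then rigid:
\begin{itemize}
\item $S$ is not rational \cite{Segre},
\item a minimal cubic surface birational to $S$ is isomorphic to $S$ \cite{Manin}, see also \cite[Chapter 2]{KSC},
\item $S$ is not birational to a conic bundle, see, e.g., \cite{Isk}.
\end{itemize}
The Zariski cancellation problem, for cubic surfaces, asks whether these statements survive multiplication by projective spaces. The first one does, because of obstructions in Galois cohomology \cite{TY}. Our main result is that the other two do not:

\begin{theo}[Theorem~\ref{thm:family}]
\label{thm:main}
Let $k$ be a Hilbertian field of characteristic zero, e.g., a number field, and $b\in k$ a nonsquare of the form $b_1^2+3b_2^2$. Let $X$ be the Ch\^atelet surface
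$$
y^2-bw^2=(x+1)(x+4)(x+9).
$$
There are infinitely many pairwise nonbirational minimal cubic surfaces $S$ over $k$ such that $S\times\bP^4$ is birational to $X\times \bP^4$.
\end{theo}

Every Hilbertian field contains such an element $b$. For $k=\bQ$ and $b=3$, one of these surfaces is
\begin{equation}
\label{eqn:example}
144(3r-2u)(u^2+v^2)=144r^3-143s(3r-5s)(r+s).
\end{equation}
Over local fields, the construction reaches all Ch\^atelet surfaces whose degenerate fibers lie over rational points:

\begin{theo}[Proposition~\ref{prop:local}]
\label{thm:main2}
Let $k$ be a $p$-adic field, $b\in k$ a nonsquare, and $f\in k[x]$ a cubic polynomial with three distinct roots in $k$. Then the surface $y^2-bw^2=f(x)$ is stably birational to a minimal cubic surface.
\end{theo}

The first counterexamples to the Zariski problem were the stably rational, nonrational Ch\^atelet surfaces of \cite{BCTSSD}. They rest on the rationality of torsors under tori, in the framework of \cite{CTS}, and we take this method from there. Rationality of universal torsors can fail for del Pezzo surfaces of degree 1 and 2; see \cite{STZ}, which also surveys the cases in which it holds. We are not aware of earlier examples of stably birational, nonisomorphic minimal cubic surfaces. In the opposite direction, Voisin has shown that a very general complex cubic threefold is determined, among smooth cubic threefolds, by its stable birational type \cite{Voisin}.

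We work with surfaces of the form
$$
z_0z_+z_-=C(s,r),\qquad z_0+z_++z_-=3r,
$$
where $C$ is a binary cubic, and $z_\pm$ may be conjugate. The proof has three steps:
\begin{itemize}
\item for suitable $C$, a product of two conics over such a surface is rational; we obtain this from two Hermitian determinantal equations (Section~\ref{sect:torsors}),
\item a fiberwise $3$-isogeny relates the surfaces given by $C$ and $r^3-C$; together with the first step, it makes them stably birational (Section~\ref{sect:stable}),
\item one can choose $C$ split and $r^3-C$ irreducible, so that one surface is a conic bundle and the other is minimal (Section~\ref{sect:chatelet}).
\end{itemize}
The criterion for stable birationality used in the second step is proved in Section~\ref{sect:gen}. It follows the familiar pattern of viewing one variety as a rational fibration over each of two bases. Consequences for rational points are recorded in Section~\ref{sect:arith}.

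Our surfaces are special: they have Eckardt points. We do not classify minimal cubic surfaces up to stable birationality, and we do not know whether $\bP^4$ can be replaced by a smaller projective space.

\section{Generalities}
\label{sect:gen}

In what follows, $k$ has characteristic zero, $\bar k$ is an algebraic closure, and $\fg$ is the Galois group of $\bar k/k$. We write $\sim$ for birationality over the ground field. We fix a nonsquare $b\in k^\times$.

\subsection*{Brauer groups}
We use the following standard facts, see \cite{CTSk}. Here, $S$ is a smooth projective geometrically integral variety over $k$.
\begin{itemize}
\item $\Br(S)$ is the subgroup of classes in $\Br(k(S))$ with trivial residues along all prime divisors of $S$. It is functorial for dominant rational maps, and equals $\Br(k)$ when $S$ is rational.
\item For every field $F/k$, evaluation of a class in $\Br(S)$ on zero-cycles of $S_F$ factors through rational equivalence.
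\item For a smooth conic $Q$ over a field $F$, the kernel of $\Br(F)\to\Br(F(Q))$ is generated by the class of $Q$. This class determines $Q$.
\end{itemize}
For a field $F/k$, let $\rB(F)\subset \Br(F)$ be the group of classes split by $\sqrt b$, i.e., of quaternion symbols $(b,f)$, with $f\in F^\times$. Put
$$
\rB(S):=\Br(S)\cap\rB(k(S)).
$$
These groups are $\bF_2$-vector spaces.

\subsection*{Products of conics}
Given $\alpha_i=(b,f_i)\in\rB(k(S))$, for $i=1,2$, let
$$
S[\alpha_1,\alpha_2]\dashrightarrow S
$$
be a variety whose generic fiber is the product of the conics
$$
y_i^2-bw_i^2=f_i,\qquad i=1,2.
$$
Generically, this is a torsor under the square of the norm one torus of $k(\sqrt b)/k$.

\begin{lemm}
\label{lemm:span}
The birational type of $S[\alpha_1,\alpha_2]$ depends only on the subgroup generated by $\alpha_1$ and $\alpha_2$.
\end{lemm}

\begin{proof}
Two generating pairs differ by an element of $\GL_2(\bF_2)$. This group is generated by the transposition and by $(\alpha_1,\alpha_2)\mapsto(\alpha_1,\alpha_1+\alpha_2)$. The latter is realized by multiplying $y_2+\sqrt b\,w_2$ by $y_1+\sqrt b\,w_1$.
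\end{proof}

\subsection*{Cubic surfaces}
We say that a smooth cubic surface $S$ satisfies Condition {\bf (R)} if
\begin{equation}
\label{eqn:R}
S[\alpha_1,\alpha_2]\ \text{ is $k$-rational, for some }\ \alpha_1,\alpha_2\in\rB(S).
\end{equation}
In this case, $S(k)$ is Zariski dense.

\begin{lemm}
\label{lemm:translate}
Assume \eqref{eqn:R}. Then
\begin{enumerate}
\item $\rB(S)$ is generated by $\alpha_1,\alpha_2$, and $\rB(k)$,
\item for every field $F/k$ and every $x\in S(F)$, the variety
$$
S_F[\alpha_1+\alpha_1(x),\,\alpha_2+\alpha_2(x)]
$$
is $F$-rational.
\end{enumerate}
\end{lemm}

\begin{proof}
A class in $\rB(S)$ becomes constant on the rational variety $S[\alpha_1,\alpha_2]$. It is thus the sum of a constant and an element of $\langle\alpha_1,\alpha_2\rangle$. The constant is split by $k(S)(\sqrt b)$, and hence by $k(\sqrt b)$, as $S(k)\neq\varnothing$. This proves (1).

By \eqref{eqn:R}, the points $q\in S(F)$ with $\alpha_1(q)=\alpha_2(q)=0$ are Zariski dense. Choose one of them so that the line through $x$ and $q$ meets $S$ in three distinct points $x,q,p$. Let $\iota$ be the birational involution of $S_F$ given by projection from $p$. The zero-cycles cut out by lines are rationally equivalent. We apply this to the line through $x$ and $q$, and to the line through $p$ and the generic point, and obtain
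$$
\alpha_i+\iota^*\alpha_i+\alpha_i(p)=\alpha_i(x)+\alpha_i(q)+\alpha_i(p).
$$
Thus $\iota^*\alpha_i=\alpha_i+\alpha_i(x)$, which gives (2).
\end{proof}

\begin{prop}
\label{prop:compare}
Let $S$ and $S'$ be smooth cubic surfaces satisfying Condition {\bf (R)}, for the same $b$. Assume that there are dominant rational maps
$$
\varphi:S\dashrightarrow S',\qquad \psi:S'\dashrightarrow S
$$
of odd degrees. Then $S\times\bP^4\sim S'\times\bP^4$.
\end{prop}

\begin{proof}
By restriction and corestriction, $\varphi^*$ and $\psi^*$ induce injections between
$$
\rB(S)/\rB(k)\quad\text{and}\quad \rB(S')/\rB(k).
$$
These spaces have dimension at most 2, by Lemma~\ref{lemm:translate}(1). It follows that $\varphi^*$ and $\psi^*$ are isomorphisms between $\rB(S)$ and $\rB(S')$. The automorphism $\theta=\varphi^*\psi^*$ of $\rB(S)$ is trivial on $\rB(k)$, and $\theta^6$ is trivial on the quotient; hence $\theta^{12}=1$. Replacing $\psi$ by $\psi\circ(\varphi\circ\psi)^{11}$, we may assume that $\varphi^*\psi^*=1$.

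Let $\alpha_i\in\rB(S)$ and $\alpha_i'\in\rB(S')$ be as in \eqref{eqn:R}. Put $\beta_i=\psi^*\alpha_i$ and
$$
Z:=(S\times S')[\alpha_1+\beta_1,\,\alpha_2+\beta_2].
$$
The map $\psi$ is a point $x\in S(k(S'))$, with $\alpha_i(x)=\beta_i$. By Lemma~\ref{lemm:translate}(2), the generic fiber of $Z$ over $S'$ is rational, so that $Z\sim S'\times\bP^4$.

Now let $F=k(S)$, and view $\varphi$ as a point $x'\in S'(F)$. Then $\beta_i(x')=\alpha_i$, and the generic fiber of $Z$ over $S$ is
$$
S'_F[\beta_1+\beta_1(x'),\,\beta_2+\beta_2(x')].
$$
The homomorphism $\beta\mapsto\beta+\beta(x')$ vanishes on $\rB(k)$, and each of the pairs $\beta_1,\beta_2$ and $\alpha_1',\alpha_2'$ generates $\rB(S')/\rB(k)$. By Lemma~\ref{lemm:span}, we may replace $\beta_i$ by $\alpha_i'$. Lemma~\ref{lemm:translate}(2), applied to $S'$, yields $Z\sim S\times\bP^4$.
\end{proof}

\section{Rational torsors over cubic surfaces}
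\label{sect:torsors}

Let $C\in k[s,r]$ be a binary cubic form and $a\in k^\times$. Put
$$
C^*:=r^3-C,
$$
and let $S(C,a)\subset\bP^3_{s,r,u,v}$ be the surface
\begin{equation}
\label{eqn:S}
(3r-2u)(u^2-av^2)=C(s,r).
\end{equation}
In terms of $z_0=3r-2u$ and $z_\pm=u\pm\sqrt a\,v$, it is given by
$$
z_0z_+z_-=C,\qquad z_0+z_++z_-=3r.
$$
This is an equation of Cayley--Salmon type, see \cite[Chapter 9]{Dol}.

A {\em splitting} of $C$ is an unordered triple $\sigma$ of linear forms in $\bar k[s,r]$ with
$$
\sigma_1\sigma_2\sigma_3=C,\qquad \sigma_1+\sigma_2+\sigma_3=3r.
$$
It is {\em rational} if it is preserved by $\fg$. We call $C$ {\em admissible} if
\begin{itemize}
\item $C$ and $C^*$ are squarefree, and
\item $C$ has three distinct rational splittings.
\end{itemize}

\begin{lemm}
\label{lemm:minimal}
Let $C$ be admissible. Then $S=S(C,a)$ is smooth. If $C$ is irreducible over $k$ and $a\cdot\disc(C)$ is not a square, then $S$ is minimal.
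\end{lemm}

\begin{proof}
At a singular point, there is a scalar $\mu$ with
$$
z_+z_-=z_0z_-=z_0z_+=\mu,\qquad \partial_sC=0,\qquad \partial_rC=3\mu.
$$
If $\mu=0$, then $s=r=0$, since $C$ is squarefree; two of the $z_i$ vanish, and then so does the third. If $\mu\ne0$, then $z_0=z_+=z_-=r\neq 0$, and both partial derivatives of $C^*$ vanish. Neither is possible.

The 27 lines on $S$ are as follows:
\begin{itemize}
\item 9 lines $\{z_i=\sigma_j=0\}$, which do not depend on the splitting $\sigma$,
\item for each of the three splittings $\sigma$, the 6 lines
$$
\ell_{\sigma,\pi}=\{z_i=\sigma_{\pi(i)}\ \text{ for all } i\},
$$
indexed by bijections $\pi:\{0,+,-\}\to\{1,2,3\}$.
\end{itemize}
If $C$ is irreducible, some element of $\fg$ fixes $\sqrt a$ and permutes the $\sigma_j$ cyclically. It sends each of the first 9 lines to a different line in the same plane $z_i=0$. An element of $\fg$ changing the sign of $\sqrt{a\cdot\disc(C)}$ sends $\ell_{\sigma,\pi}$ to $\ell_{\sigma,\pi'}$, where $\pi'\pi^{-1}$ is a transposition $(j,l)$. These two lines meet at the point where $\sigma_j=\sigma_l$. Thus every line meets one of its other conjugates.
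\end{proof}

The main result of this section is the following.

\begin{theo}
\label{thm:torsor}
Let $C$ be admissible, and assume that $a\cdot\disc(C)\in b\,k^{\times2}$. Then $S=S(C,a)$ satisfies Condition {\bf (R)}.
\end{theo}

The proof occupies the rest of the section. We fix two distinct rational splittings $\sigma$ and $\tilde\sigma$, numbered so that
$$
\tilde\sigma_j=\lambda_j\sigma_j,\qquad \lambda_1\lambda_2\lambda_3=1.
$$
The $\sigma_j$ are pairwise nonproportional, and $\sum_j(\lambda_j-1)\sigma_j=0$ is the unique linear relation between them, up to scalars. In particular, $\lambda_j\neq1$ for all $j$. The forms $z_i,\sigma_j$ embed $S$ into a twisted form of $\bP^5$, with image
\begin{equation}
\label{eqn:P5}
z_0z_+z_-=\sigma_1\sigma_2\sigma_3,\qquad
z_0+z_++z_-=\sum_j\sigma_j=\sum_j\lambda_j\sigma_j.
\end{equation}
Let $L$ be the cubic \'etale algebra corresponding to the $\fg$-set $\{\sigma_1,\sigma_2,\sigma_3\}$. Its discriminant is $\delta:=\disc(C)$, modulo squares. Put $K=k(\sqrt b)$.

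\subsection*{Brauer classes}
Let $e_2$ be the second elementary symmetric function, and put
$$
\alpha_1=\Bigl(b,\ \delta\,\frac{e_2(z)-e_2(\sigma)}{r^2}\Bigr),\qquad
\alpha_2=\Bigl(b,\ \delta\,\frac{e_2(z)-e_2(\tilde\sigma)}{r^2}\Bigr).
$$
Classes of order two on cubic surfaces are described in general in \cite{SD}, \cite{EJ}; here a direct check suffices.

\begin{lemm}
\label{lemm:unram}
We have $\alpha_1,\alpha_2\in\rB(S)$.
\end{lemm}

\begin{proof}
On $S$, we have the identity
\begin{equation}
\label{eqn:polys}
\prod_j(T-\sigma_j)-\prod_i(T-z_i)=\bigl(e_2(\sigma)-e_2(z)\bigr)\,T.
\end{equation}
Thus $e_2(z)-e_2(\sigma)$ vanishes exactly on the lines $\ell_{\sigma,\pi}$. At the generic point of such a line, the two cubic polynomials in \eqref{eqn:polys} coincide and are separable. Their discriminants are $a$ and $\delta$, respectively, times squares of forms defined over $k$. Hence $a\delta$, and with it $b$, is a square in the residue field of the corresponding prime divisor of $S$. All residues of $\alpha_1$ are therefore trivial. The same applies to $\alpha_2$.
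\end{proof}

\subsection*{Hermitian matrices}
Let $H$ be the 9-dimensional $k$-vector space of Hermitian forms on the dual of the $K$-vector space $L\otimes_k K$. Over $\bar k$, it is the space of $3\times3$ matrices $A=(A_{jl})$. An element $\gamma\in\fg$ acts on the coordinates by
$$
A_{jl}\mapsto
\begin{cases}
A_{\gamma(j)\gamma(l)}&\text{if }\gamma(\sqrt b)=\sqrt b,\\
A_{\gamma(l)\gamma(j)}&\text{otherwise}.
\end{cases}
$$
Let $\bP(H)^\circ$ be the torus of matrices with nonzero entries, modulo scalars, with entrywise multiplication. The six monomials of the determinant,
\begin{align*}
z_0&=A_{11}A_{22}A_{33},& z_+&=A_{12}A_{23}A_{31},& z_-&=A_{21}A_{32}A_{13},\\
\sigma_1&=A_{11}A_{23}A_{32},& \sigma_2&=A_{22}A_{13}A_{31},& \sigma_3&=A_{33}A_{12}A_{21},
\end{align*}
define a homomorphism
$$
\mu:\bP(H)^\circ\to \Pi:=\{z_0z_+z_-=\sigma_1\sigma_2\sigma_3\neq0\}
$$
to a 4-dimensional torus in the ambient space of \eqref{eqn:P5}. Both odd permutations and transposition exchange $z_+$ and $z_-$. Since $a\equiv b\delta$ modulo squares, $\mu$ is defined over $k$.

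Every $2\times2$ minor of $A$ is the difference of two of these monomials, divided by an entry of $A$. It follows that the kernel $G$ of $\mu$ is the 4-dimensional torus of matrices $(t_jt_l')$ of rank one, and that $\mu$ is surjective.

Let $A^\lambda$ be the matrix obtained from $A$ by multiplying each diagonal entry $A_{jj}$ by $\lambda_j$. The map $A\mapsto A^\lambda$ is a $k$-linear automorphism of $H$, compatible with the action of $G$, and
$$
\det A=\sum_iz_i-\sum_j\sigma_j,\qquad
\det A^\lambda=\sum_iz_i-\sum_j\lambda_j\sigma_j.
$$
By \eqref{eqn:P5}, the variety
$$
\{\det A=\det A^\lambda=0\}\subset\bP(H)^\circ
$$
is a $G$-torsor over $S\cap\Pi$. It is geometrically integral, of dimension 6. Let $W$ be its open subset on which $A$ and $A^\lambda$ have rank 2. It is $G$-invariant, and it is nonempty, since the matrices of rank one form a fourfold in $\bP(H)$.

\subsection*{Rationality}
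Let $R$ be the Weil restriction, from $K$ to $k$, of the projective plane $\bP(L\otimes_kK)$. It is $k$-rational, and its geometric points are pairs $\xi=([x],[x'])\in\bP^2\times\bP^2$. The torus $G$ acts on $R$ by $(x_j,x_l')\mapsto(t_jx_j,t_l'x_l')$, and is identified with an open subset of $R$. Put
$$
H_\xi:=\{x\,w^{t}+w'\,x'^{\,t}\ \mid\ w,w'\in\bar k^3\}.
$$
This is the 5-dimensional space of bilinear forms vanishing on $x^\perp\times x'^\perp$. For $A\ne0$, the set
$$
Q_A:=\{\xi\ \mid\ A\in H_\xi\}
$$
is
\begin{itemize}
\item empty, if $A$ has rank 3,
\item isomorphic to $\bP^1$, if $A$ has rank 2: here $x$ lies in the image of $A$, and determines $x'$,
\item a union of two planes, if $A$ has rank 1.
\end{itemize}
Consider the incidence variety
$$
I:=\{([A],\xi,\eta)\ \mid\ A\in H_\xi,\ A^\lambda\in H_\eta\}\subset\bP(H)\times R\times R,
$$
and let $I^\circ\subset I$ be the open subset lying over $W$. It is a $\bP^1\times\bP^1$-bundle over $W$, and is thus geometrically integral, of dimension 8.

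\begin{lemm}
\label{lemm:birational}
The projection $I^\circ\to R\times R$ is birational.
\end{lemm}

\begin{proof}
We work over $\bar k$. Each fiber of $I\to R\times R$ is the projectivization of the intersection of two 5-dimensional subspaces of a 9-dimensional space, and is thus a nonempty linear space. We claim that
$$
\dim(I\setminus I^\circ)\le7.
$$
Granting this, a general fiber is contained in $I^\circ$. Since $\dim I^\circ=\dim(R\times R)$, it is finite, and hence a single point.

There are three cases to consider.

Assume that $A$ and $A^\lambda$ have rank 2, and that some entry $A_{jl}$ vanishes. On the hyperplane $A_{jl}=0$, the cubic $\det A$ is irreducible, and it involves some of the monomials $z_i$. The cubic
$$
\det A-\det A^\lambda=\sum_m(\lambda_m-1)\sigma_m
$$
is nonzero on this hyperplane, and involves none of them. So $[A]$ varies in dimension at most 5, and this part of $I$ has dimension at most $5+1+1$.

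If exactly one of $A,A^\lambda$ has rank one, the dimension is at most $4+2+1$.

If both have rank one, then $[A]$ lies in a proper closed subset of the fourfold of rank one matrices: indeed, when all entries of $A$ equal 1, the matrix $A^\lambda$ has a minor equal to $\lambda_1-1\neq 0$. The dimension is at most $3+2+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsor}]
The map in Lemma~\ref{lemm:birational} is $G$-equivariant, for the diagonal action on $R\times R$. Therefore,
$$
I^\circ/G\sim (G\times G)/G\simeq G\sim R
$$
is $k$-rational. On the other hand, the families $Q_A$ and $Q_{A^\lambda}$ descend along the $G$-torsor $W$, so that the generic fiber of $I^\circ/G$ over $S$ is a product of two conics. Let $q_1,q_2\in\Br(k(S))$ be their classes. In view of Lemma~\ref{lemm:unram}, it remains to show that $q_i=\alpha_i$.

The algebra $L$ has a factor of odd degree, over which $G$ becomes a quasi-trivial torus. So the generic fiber of $W$ over $S$ has a point of odd degree, and it suffices to compare $q_i$ and $\alpha_i$ over $F=k(W)$.

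Let $A\in H(F)$ represent the generic point of $W$. Then $Q_A$ is the conic of isotropic lines of the binary Hermitian form induced by $A$ modulo its radical. Its class is $(b,-d)$, where $d$ is the determinant of this form. The principal $2\times2$ minors of $A$ are
$$
m_j=\frac{z_0-\sigma_j}{A_{jj}},\qquad j=1,2,3;
$$
they define an element $m\in F\otimes_kL$. Substituting $T=z_0$ in \eqref{eqn:polys}, we find
$$
m_1m_2m_3=e_2(\sigma)-e_2(z)\neq0.
$$
Over a factor $L_j$ of $L$, we have $L\otimes_kL_j=L_j\times L'$, where $L'$ is quadratic, of discriminant $\delta$. The restriction of $A$ to the dual of $L'\otimes_k K$ is nondegenerate. Its determinant, in a basis defined over $L_j$, is $\delta m_j$, up to squares. Thus
$$
q_1=(b,-\delta m)\quad\text{in }\ \Br(F\otimes_kL).
$$
Taking the corestriction to $F$ gives
$$
q_1=3q_1=(b,-\delta^3m_1m_2m_3)=\alpha_1.
$$
The same computation for $A^\lambda$ gives $q_2=\alpha_2$.
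\end{proof}

\section{Stable birationality}
\label{sect:stable}

Here, we compare the surfaces attached to $C$ and $C^*$.

\subsection*{Isogenies}
The fibers of $(s:r)$ on $S(C,a)$ are plane cubics, on which the cyclic permutation of the $z_i$ is a translation of order 3. We write down the classical quotient isogeny.

\begin{lemm}
\label{lemm:isogeny}
Assume that $C$ and $C^*$ are squarefree. There are dominant rational maps of degree 3
$$
S(C,a)\dashrightarrow S(C^*,-3a),\qquad S(C^*,-3a)\dashrightarrow S(C,a).
$$
\end{lemm}

\begin{proof}
We work in the chart $r=1$. Put
$$
c^*=C^*(s,1),\qquad p=e_2(z)-3,\qquad n=(z_0-u)^2-av^2.
$$
The $z_i-1$ are the roots of $T^3+pT+(p+c^*)$. Computing the discriminant of this polynomial in two ways, we obtain
$$
4an^2v^2=-4p^3-27(p+c^*)^2.
$$
Set
$$
u'=\frac{3(p+c^*)}{2p},\qquad v'=\frac{nv}{3p}.
$$
Then
$$
3-2u'=-\frac{3c^*}{p},\qquad u'^2+3av'^2=-\frac p3,
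$$
so that $(s:1:u':v')$ lies on $S(C^*,-3a)$. Over $\bar k$, the field generated by $s,u',v'$ is generated by $s$, $e_2(z)$, and the product of the differences of the $z_i$. This is the fixed field of the cyclic permutation, and the map has degree 3. For the second map, note that $C^{**}=C$ and $S(C,9a)\simeq S(C,a)$.
\end{proof}

\subsection*{Splittings}
The two surfaces have isomorphic plane sections $v=0$. We use symmetric determinantal representations of this curve to transfer splittings.

\begin{lemm}
\label{lemm:dual}
If $C$ is admissible, then so is $C^*$.
\end{lemm}

\begin{proof}
For a squarefree binary cubic $P$, put
$$
F_P(s,r,u):=P(s,r)+2u^3-3ru^2.
$$
Let $\mathcal M(P)$ be the set of symmetric $3\times3$ matrices $M$ of linear forms over $\bar k$ with $\det M=F_P$, modulo $M\mapsto g^tMg$, where $\det g=\pm1$. We claim that the $\fg$-equivariant map
$$
\sigma\mapsto M_\sigma=
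\begin{pmatrix}
\sigma_1&u&u\\
u&\sigma_2&u\\
u&u&\sigma_3
\end{pmatrix}
$$
is a bijection from the set of splittings of $P$ to $\mathcal M(P)$.

Write $M=M_0(s,r)+uB$. Since $\det M_0=P$ is squarefree, we may assume that $M_0$ is diagonal, with pairwise nonproportional entries $l_1,l_2,l_3$. The coefficient of $u$ in $\det M$ is
$$
B_{11}l_2l_3+B_{22}l_1l_3+B_{33}l_1l_2=0,
$$
whence $B_{jj}=0$ for all $j$. The coefficient of $u^3$ then gives $B_{12}B_{13}B_{23}=1$. Applying $g=\mathrm{diag}(B_{23},B_{13},B_{12})$, we bring $M$ to the form $M_\sigma$, and the coefficient of $u^2$ shows that $\sigma$ is a splitting. This proves surjectivity.

If $g^tM_\sigma g=M_{\sigma'}$, then $g$ permutes the kernels of the singular members of the diagonal pencils, and is a monomial matrix. The product of any two of its nonzero entries is 1, so these entries are all equal to $1$, or all equal to $-1$. Thus $\sigma'$ is a reordering of $\sigma$, proving the claim.

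Finally, we have
$$
F_{C^*}(s,r,u)=-F_C(s,r,r-u).
$$
Therefore, $M(s,r,u)\mapsto-M(s,r,r-u)$ is a $\fg$-equivariant bijection from $\mathcal M(C)$ to $\mathcal M(C^*)$.
\end{proof}

\begin{theo}
\label{thm:duality}
Let $C$ be admissible. Assume that, modulo squares,
$$
a\cdot\disc(C)\equiv b,\qquad \disc(C^*)\equiv-3\,\disc(C).
$$
Then
$$
S(C,a)\times\bP^4\sim S(C^*,-3a)\times\bP^4.
$$
\end{theo}

\begin{proof}
By Lemma~\ref{lemm:dual}, $C^*$ is admissible, and we have $-3a\cdot\disc(C^*)\equiv b$. By Theorem~\ref{thm:torsor}, both surfaces satisfy Condition {\bf (R)}, for the same $b$. We conclude by Lemma~\ref{lemm:isogeny} and Proposition~\ref{prop:compare}.
\end{proof}

\section{Ch\^atelet surfaces}
\label{sect:chatelet}

Let $X$ be a smooth projective model of
$$
y^2-bw^2=f(x),\qquad f(x)=(x-x_1)(x-x_2)(x-x_3),
$$
with distinct $x_1,x_2,x_3\in k$. For $t\in k$, write
$$
f(t+\tau)=\tau^3+p_2\tau^2+p_1\tau+p_0,\qquad \Delta:=p_2^2-4p_1.
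$$
Thus $p_0=f(t)$ and $p_1=f'(t)$; at $t=x_1$, we have $\Delta=(x_2-x_3)^2$. When $\Delta\neq0$, put
\begin{equation}
\label{eqn:h}
h_t(T):=T^3-g\,(T^2+p_2T+p_1),\qquad g:=\frac{27p_0}{\Delta}.
\end{equation}

\begin{prop}
\label{prop:chatelet}
Let $t\in k$ be such that
\begin{enumerate}
\item $\Delta$ is a nonzero square,
\item $f(t)$ is a nonzero norm from $k(\sqrt b)$,
\item $h_t$ is irreducible over $k$.
\end{enumerate}
Then
$$
S_t:\quad 27(3r-2u)(u^2+3bv^2)=s^3\,h_t(3r/s)
$$
is a smooth minimal cubic surface, and $S_t\times\bP^4\sim X\times\bP^4$.
\end{prop}

\begin{proof}
Put
$$
\rho=3r,\qquad \gamma=p_0/\Delta,\qquad Q=\rho^2+p_2\rho s+p_1s^2,\qquad C=\gamma sQ.
$$
Then $27C^*=s^3h_t(\rho/s)$, so that $S_t=S(C^*,-3b)$. By (1), $C$ is a product of three pairwise nonproportional linear forms over $k$, and $\disc(C)$ is a nonzero square. Next,
\begin{align*}
\disc(h_t)&=g^2\bigl(\Delta g^2+(4p_2^3-18p_1p_2)g-27p_1^2\bigr)\\
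&=-\frac{27g^2}{\Delta}\,\disc(f).
\end{align*}
Thus $C^*$ is squarefree, and $\disc(C^*)\equiv-3$ modulo squares.

Consider the binary quadratic form
\begin{align*}
q_\tau(\rho,s)&:=\tau(\rho-\tau s)^2-4\gamma Q\\
&=(\tau-4\gamma)\rho^2-2(\tau^2+2\gamma p_2)\rho s+(\tau^3-4\gamma p_1)s^2.
\end{align*}
One quarter of its discriminant is
\begin{equation}
\label{eqn:discq}
(\tau^2+2\gamma p_2)^2-(\tau-4\gamma)(\tau^3-4\gamma p_1)=4\gamma f(t+\tau).
\end{equation}
For each of the three nonzero values $\tau=x_i-t$, the form $q_\tau$ is therefore a square over $\bar k$. The polynomial
$$
T^2-(\rho-\tau s)T+\gamma Q/\tau
$$
has discriminant $q_\tau/\tau$, so its roots are linear forms. Together with $\tau s$, they form a rational splitting of $C$. These three splittings differ in their member proportional to $s$. Hence $C$ is admissible. By Lemmas~\ref{lemm:dual} and~\ref{lemm:minimal}, $S_t$ is smooth and minimal, and Theorem~\ref{thm:duality} gives
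$$
S_t\times\bP^4\sim S(C,b)\times\bP^4.
$$

It remains to identify $S(C,b)$. It contains the line $z_0=s=0$. Substituting $z_0=\tau s$, i.e., $2u=\rho-\tau s$, into \eqref{eqn:S}, we obtain the residual conic
$$
4b\tau v^2=q_\tau(\rho,s)
$$
over $k(\tau)$. Evaluating at a $k$-rational zero of $Q$, we see that $q_\tau$ represents $\tau$. By \eqref{eqn:discq}, it is equivalent to $\tau\langle1,-\gamma f(t+\tau)\rangle$. Thus $S(C,b)$ is birational to
$$
y^2-bw^2=\gamma f(t+\tau).
$$
By (1) and (2), $\gamma$ is a norm from $k(\sqrt b)$, and this surface is birational to $X$.
\end{proof}

\subsection*{Hilbertian fields}
For a suitable $f$, conditions (1) and (2) hold along a rational curve.

\begin{theo}
\label{thm:family}
Let $k$ be Hilbertian, $b=b_1^2+3b_2^2$ a nonsquare, with $b_1,b_2\in k$, and
$$
f=(x+1)(x+4)(x+9).
$$
Then there are infinitely many pairwise nonbirational minimal cubic surfaces $S$ over $k$ with $S\times\bP^4\sim X\times\bP^4$.
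\end{theo}

\begin{proof}
We have $f=x^3+14x^2+49x+36$, and
$$
\Delta=-t(3t+28).
$$
The nonzero values of the form $m^2+3n^2$ make up a group, which contains $b$ and $28$. Thus the conic
$$
\Gamma:\quad b\,(m^2+3n^2)=28
$$
is $k$-rational. On $\Gamma$, put $t=-bn^2$. Then
$$
\Delta=(bmn)^2,\qquad f(t)=(1-bn^2)(4-bn^2)(9-bn^2),
$$
so that conditions (1) and (2) of Proposition~\ref{prop:chatelet} hold at all but finitely many points of $\Gamma(k)$.

The function $g=27f(t)/\Delta$ has a simple zero at $t=-1$, where $p_1\neq0$. By Eisenstein's criterion, $h_t$ is irreducible over $\bar k(t)$. It remains irreducible over $\bar k(\Gamma)$, which has degree 4 over $\bar k(t)$. By Hilbert's irreducibility property, for every finite extension $N/k$ there are infinitely many points of $\Gamma(k)$ at which $h_t$ is irreducible over $N$ \cite[Corollary 12.2.3]{FJ}.

We now choose surfaces $S_t$ one at a time, taking for $N$ a field over which all lines on the preceding ones are defined. The field of definition of the lines on $S_t$ contains the roots of $h_t$, by the list in the proof of Lemma~\ref{lemm:minimal}. The surfaces are therefore pairwise nonisomorphic. Being minimal, they are pairwise nonbirational, by Manin's theorem \cite{Manin}, \cite[Chapter 2]{KSC}.
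\end{proof}

\begin{exam}
Let $k=\bQ$, $b=3$, and $(m,n)=(2,\frac43)$. Then
$$
t=-\frac{16}3,\quad p_2=-2,\quad p_1=-15,\quad p_0=\frac{572}{27},\quad \Delta=64,\quad g=\frac{143}{16}.
$$
The polynomial $h_t$ is Eisenstein at 11. After rescaling $v$, the surface $S_t$ becomes \eqref{eqn:example}.
\end{exam}

\subsection*{Local fields}
Here we take $t$ close to a root of $f$.

\begin{prop}
\label{prop:local}
Let $k$ be a $p$-adic field, $b\in k$ a nonsquare, and $f\in k[x]$ a cubic polynomial with three distinct roots in $k$. Let $X$ be a smooth projective model of $y^2-bw^2=f(x)$. Then $X\times\bP^4\sim S\times\bP^4$, for some minimal cubic surface $S$ over $k$.
\end{prop}

\begin{proof}
Rescaling $x,y,w$, we may assume that $f$ is monic. Let $\nu$ be the valuation and $\varpi$ a uniformizer. Put
$$
t=x_1+f'(x_1)\varpi^{2m}.
$$
As $m\to\infty$, the quotients
$$
\frac{f(t)}{(f'(x_1)\varpi^m)^2},\qquad \frac{\Delta}{(x_2-x_3)^2}
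$$
tend to 1, and are eventually squares. This gives conditions (1) and (2) of Proposition~\ref{prop:chatelet}. For large $m$, the numbers $\nu(g)-2m$ and $\nu(p_1)$ are constant, and $\nu(p_2)$ is bounded from below. The Newton polygon of \eqref{eqn:h} is then a single segment, and all roots have valuation $\nu(gp_1)/3$. Choosing $m$ so that this is not an integer, we obtain (3).
\end{proof}

\section{Arithmetic applications}
\label{sect:arith}

Let $k$ be a number field. By \cite{CTSSD}, the rational points on a Ch\^atelet surface over $k$ are dense in its Brauer--Manin set, and fall into finitely many $R$-equivalence classes. For smooth projective geometrically rational varieties, both properties depend only on the stable birational type, see \cite[Chapter 13]{CTSk} and \cite[Proposition 10]{CTS77}. They therefore pass to our surfaces, although these carry no conic bundle structure:

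\begin{coro}
Let $S_t$ be a minimal cubic surface as in Proposition~\ref{prop:chatelet}, over a number field $k$. Then
\begin{enumerate}
\item $S_t(k)$ is dense in the Brauer--Manin set of $S_t$,
\item $S_t(k)/R$ is finite, and is in bijection with $X(k)/R$.
\end{enumerate}
In particular, all surfaces in Theorem~\ref{thm:main} have the same number of $R$-equivalence classes.
\end{coro}

\end{document}
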